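\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{openproblem}{Open Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mZ}{\mathcal{Z}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Tr}{\operatorname{Tr}}
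\newcommand{\cLS}{c_{\mathrm{LS}}}
\newcommand{\cMLS}{c_{\mathrm{MLS}}}
\newcommand{\per}{\mathrm{per}}

\title[Pinned droplets and the log-Sobolev constant]{Pinned droplets and the logarithmic Sobolev constant of the Ising model with plus boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Glauber dynamics for the low-temperature Ising model on a cube of side $L$ in $\Z^d$ with plus boundary conditions. Motion by mean curvature predicts a logarithmic Sobolev constant of order $L^2$ in every dimension, and Bodineau and Martinelli proved a lower bound of this order, up to logarithms. We show that the prediction is false for every $d\geq 5$. At any fixed, sufficiently low temperature, the logarithmic Sobolev constant, the time scale for exponential decay of the free energy, and the uniform mixing time are all at least $L^{d-2}$, up to logarithms. The reason is that the lattice pins a macroscopic droplet everywhere except near a one-dimensional frame. For $d\geq4$, we also prove that the relaxation time becomes at least stretched exponential in $L$ if two directions of the cube are made periodic, and that the mixing time does so if a thin neighborhood of the edges of the cube is frozen to minus.
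\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and Motivation}\label{ss:background}
Let $\Lambda_L=\{1,\dots,L\}^d$, and let $\mu$ be the nearest-neighbor Ising measure on $\{-1,+1\}^{\Lambda_L}$ at inverse temperature $\beta$, with zero external field and with all spins outside $\Lambda_L$ equal to $+1$. A Glauber dynamics for $\mu$ is a Markov process with generator
\begin{equation}\label{eq:generator}
\mathcal{L}f(\sigma)=\sum_{x\in\Lambda_L}c(x,\sigma)\big(f(\sigma^x)-f(\sigma)\big),
\end{equation}
where $\sigma^x$ is $\sigma$ with the spin at $x$ reversed, and the rates $c(x,\sigma)\in(0,1]$ are in detailed balance with $\mu$. Write $\mE$ for its Dirichlet form. If the law of the process at time $t$ has density $f_t$ with respect to $\mu$, then its excess free energy $\Ent_\mu(f_t)=\mu(f_t\log f_t)$ obeys
\begin{equation}\label{eq:dissipation}
\frac{d}{dt}\Ent_\mu(f_t)=-\mE(f_t,\log f_t).
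\end{equation}
The \emph{logarithmic Sobolev constant} $\cLS$ and the \emph{modified logarithmic Sobolev constant} $\cMLS$ are the smallest numbers such that, for all positive $f$,
\begin{equation}\label{eq:LSI}
\Ent_\mu(f)\leq \cLS\,\mE\big(\sqrt f,\sqrt f\big),\qquad \Ent_\mu(f)\leq \cMLS\,\mE(f,\log f).
\end{equation}
By \eqref{eq:dissipation}, the free energy decays by the factor $e^{-t/\cMLS}$ from every initial law, and no smaller constant has this property. At high temperature both constants are bounded in $L$ \cite{SZ}. Our subject is their growth with $L$ at low temperature.

The standard answer comes from droplet theory \cite{Lifshitz,HF,Spohn}. A minus droplet of radius $r$ in the plus phase has free energy of order $r^{d-1}$. If its boundary moves by mean curvature, then $r$ decreases at speed of order $1/r$, so free energy is dissipated at a rate of order $r^{d-3}$. The ratio of these two quantities is largest for $r\asymp L$, which leads to the prediction
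\begin{equation}\label{eq:prediction}
\cLS\asymp L^2\qquad\text{in every dimension } d\geq2.
\end{equation}
Bodineau and Martinelli \cite{BM} gave two kinds of evidence for \eqref{eq:prediction}. They found this order in a one-dimensional model of droplet evolution based on mean curvature motion, and for the Ising model itself they proved $\cLS\geq L^2$, up to logarithmic factors, in every dimension. Whether $L^2$ is the true order has remained open, and to our knowledge no larger power of $L$ has been obtained in any dimension.

\subsection{Main Contributions}

\subsubsection{Failure of the mean curvature prediction}
We disprove \eqref{eq:prediction} in all dimensions $d\geq5$. Theorem \ref{thm:LSI} states that for every sufficiently large fixed $\beta$,
\[
\cLS\geq 4\,\cMLS\geq \frac{L^{d-2}}{(\log L)^{C}} .
\]
The uniform mixing time obeys the same lower bound (Corollary \ref{cor:uniform}). Both results come from a droplet whose free energy is $L^{d-1-o(1)}$, but which dissipates at rate at most $L^{1+o(1)}$ rather than $L^{d-3}$ (Theorem \ref{thm:bottleneck}).

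The droplet is the cube itself, rounded off at a polylogarithmic scale. Away from the one-dimensional edges of the cube, its surface is curved in some directions but invariant in at least two coordinate directions. Such a surface can recede only by nucleating islands in two-dimensional layers, and a weak curvature does not make these islands grow. Thus only a neighborhood of the edges, of volume $L^{1+o(1)}$, is able to move.

The difficulty is to say which rounded shape is stable. On a curved surface many layers can be flipped at no cost in energy per unit area, so their stability is decided by entropic corrections. We never compute these corrections. Instead, we let a weak magnetic field select the shape, and then show that the shape survives when the field is removed.

\medskip
\noindent\emph{Discussion of related prior work.}
Most results on the plus boundary problem concern the total variation mixing time in $d=2$. The successive upper bounds of \cite{Martinelli,MT,LMST} recently culminated in the polynomial bound of Ganguly and Gheissari \cite{GG}. At zero temperature, a minus cube disappears in time at most $L^{2+o(1)}$ in every dimension \cite{CMST,Lacoin}. Our results do not conflict with the expected order $L^2$ of the total variation mixing time, since our droplet is free to erode from its edges. They show that this erosion is much cheaper to stop than droplet theory suggests.

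\begin{openproblem}
Is $\cLS=L^{d-2+o(1)}$ at low temperature for all $d\geq4$? We prove only the lower bound, and our results do not decide \eqref{eq:prediction} for $d\leq4$.
\end{openproblem}

\subsubsection{Slow mixing in two related geometries}
If the edges of the cube are removed or held in place, the droplet becomes metastable. Theorem \ref{thm:periodic} shows that for $d\geq4$, with plus boundary conditions in $d-2$ directions and periodic conditions in the other two, the relaxation time is at least $\exp(L^a)$. In this geometry the droplet is a cylinder with convex cross-section, which mean curvature flow with positive mobility would collapse in time of order $L^2$. Theorem \ref{thm:frame} gives a similar bound for the mixing time in the cube when the spins within distance $L^\varepsilon$ of its edges are frozen to minus.

\subsubsection{The method}
The proof has three parts. First, in a wedge $\N^{d-2}\times\Z^2$ with a weak field, Gaussian domination in the two invariant directions forces each two-dimensional layer into a definite phase. Second, a pigeonhole argument over the field strength shows that the resulting pattern of phases stabilizes beyond a controlled distance, so that copies of it fit together on the cube. Third, we exchange clusters between the wedge measure and a restricted zero-field measure to transfer stability from the former to the latter.

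\medskip
\noindent\emph{Relation to prior work.}
Rigidity of flat interfaces is due to Dobrushin \cite{Dobrushin} and van Beijeren \cite{vB}. Gaussian domination is due to Fr\"ohlich, Simon and Spencer \cite{FSS}, and Jiang and Lang \cite{JL} recently used the associated infrared bound to rule out a roughening transition for $d\geq4$. Rounded droplets produced by a field that opposes the boundary condition were studied in $d=2$ by Schonmann and Shlosman \cite{SS}. Restricted ensembles are a classical tool in metastability \cite{CCO}. The exchange of clusters between independent samples goes back to van den Berg \cite{vdB} and Sheffield \cite{Sheffield}. As in \cite{BM}, the lower bound is finally obtained from a test function concentrated on a large droplet.

\begin{openproblem}
Does \eqref{eq:prediction} fail in high dimension at every temperature below the critical one?
\end{openproblem}

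\subsection{Structure of the Paper}
Section \ref{sec:notation} fixes notation. Section \ref{sec:results} states the main results and the two equilibrium estimates behind them. Section \ref{sec:wedge} constructs the shape of the droplet, and Section \ref{sec:pinning} proves that it is pinned. The main results are deduced in Section \ref{sec:proofs}. Appendix \ref{app:GD} proves the form of Gaussian domination that we need.

\section{Notation}\label{sec:notation}

\subsection{Lattices}
Throughout, $d\geq4$, $m:=d-2$ and $\N=\{1,2,\dots\}$. Paths and connectedness refer to nearest-neighbor adjacency, while distances and diameters refer to the sup norm. We write $B_r(x)$ for the closed ball of radius $r$, and set $\partial B_r(x):=B_r(x)\setminus B_{r-1}(x)$ and $v_n:=|B_{2n}(x)|=(4n+1)^d$. For a vector $z$ and a number $N$, the vector $z\wedge N$ has entries $\min(z_i,N)$.

Besides the cube $\Lambda_L\subset\Z^d$, we consider the partially periodic box
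\[
\Lambda_L^{\per}:=\{1,\dots,L\}^{m}\times(\Z/L\Z)^2\subset\Z^m\times(\Z/L\Z)^2 .
\]
The symbol $\Lambda$ stands for either box. For $x\in\Lambda$, let $u_i(x):=\min(x_i,L+1-x_i)$, with the convention that $u_i(x):=\infty$ if direction $i$ is periodic. The \emph{frame} of width $r$ is
\[
F_r:=\{x\in\Lambda: u_i(x)>r\text{ for at most one index } i\}.
\]
In the cube $|F_r|\leq dL(2r)^{d-1}$, and in $\Lambda_L^{\per}$ the frame is empty.

\subsection{Ising Measures}
For a finite set $V$, a boundary condition $\eta$ and $h\geq0$, let $\mu^\eta_{V,h}$ be the probability measure on configurations equal to $\eta$ outside $V$ with
\[
\mu^\eta_{V,h}(\sigma)\propto\exp\bigg(\beta\sum_{\{x,y\}:\,x\sim y,\ \{x,y\}\cap V\neq\emptyset}\sigma_x\sigma_y-h\sum_{x\in V}\sigma_x\bigg).
\]
Note that a positive $h$ favors \emph{minus} spins. We set $\mu:=\mu^+_{\Lambda,0}$. An edge is \emph{broken} if its endpoints have different spins. We use the FKG inequality and standard facts about infinite-volume Gibbs measures freely; see \cite{FV}. The constants $c,C,\kappa,\beta_0$ are positive and depend only on $d$, and $c,C$ may change from line to line. The meaning of ``large'' and ``small'' for other parameters may depend on $\beta$ as well.

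\subsection{Functionals of the Dynamics}
On either box we allow any generator of the form \eqref{eq:generator} with $0<c(x,\sigma)\leq1$ and $\mu(\sigma)c(x,\sigma)=\mu(\sigma^x)c(x,\sigma^x)$. This includes the heat-bath and Metropolis dynamics. We write $p_t$ for the transition kernel, $\Ent_\mu(f):=\mu(f\log f)-\mu(f)\log\mu(f)$, and
\[
\mE(f,f'):=\frac12\sum_{x\in\Lambda}\sum_\sigma\mu(\sigma)c(x,\sigma)\big(f(\sigma^x)-f(\sigma)\big)\big(f'(\sigma^x)-f'(\sigma)\big).
\]
The relaxation time and the uniform mixing time are
\[
t_{\mathrm{rel}}:=\sup_{f\text{ nonconstant}}\frac{\Var_\mu(f)}{\mE(f,f)},\qquad
t_{\mathrm{unif}}:=\inf\Big\{t:\max_{\sigma,\sigma'}\Big|\frac{p_t(\sigma,\sigma')}{\mu(\sigma')}-1\Big|\leq\frac12\Big\}.
\]
The mixing time $t_{\mathrm{mix}}$ is the first time at which the total variation distance to equilibrium is at most $1/4$ from every initial state.

\section{Results on Relaxation to Equilibrium}\label{sec:results}

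There is a constant $\beta_0=\beta_0(d)$ such that all statements in this section hold for every fixed $\beta\geq\beta_0$.

\subsection{Logarithmic Sobolev constants}

\begin{theorem}[Logarithmic Sobolev constants]\label{thm:LSI}
Let $d\geq4$ and $\Lambda=\Lambda_L$. For all large $L$, the constants in \eqref{eq:LSI} satisfy
\[
\cLS\geq4\,\cMLS\geq L^{d-2}(\log L)^{-C}.
\]
In particular, \eqref{eq:prediction} is false for every $d\geq5$.
\end{theorem}

This is a consequence of the following statement about the measure $\mu$ alone.

\begin{theorem}[A rare set with few exits]\label{thm:bottleneck}
Let $d\geq4$ and $\Lambda=\Lambda_L$. For all large $L$, there is a nonempty set $\mA$ of configurations such that
\[
\mu(\mA)\leq\exp\Big(-\frac{cL^{d-1}}{\log L}\Big)\qquad\text{and}\qquad
\lambda:=\sum_{x\in\Lambda}\mu\big(\sigma^x\notin\mA\,\big|\,\sigma\in\mA\big)\leq L(\log L)^C .
\]
\end{theorem}

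\begin{corollary}[Uniform mixing]\label{cor:uniform}
In the setting of Theorem \ref{thm:bottleneck}, the dynamics started from $\mu(\cdot\,|\,\mA)$ stays in $\mA$ up to time $t$ with probability at least $e^{-\lambda t}$, for every $t\geq0$. Moreover, $t_{\mathrm{unif}}\geq L^{d-2}(\log L)^{-C}$.
\end{corollary}

\begin{remark}
The general comparison of \cite{DS} gives $\cLS=O(L^d\,t_{\mathrm{rel}})$. Droplet theory predicts that $t_{\mathrm{rel}}$ is bounded in $L$ when $d\geq3$ \cite{HF,BM}. If so, the exponent in Theorem \ref{thm:LSI} is within $2$ of the truth in every dimension.
\end{remark}

\subsection{Stretched exponential lower bounds}

\begin{theorem}[Two periodic directions]\label{thm:periodic}
Let $d\geq4$ and $\Lambda=\Lambda_L^{\per}$. There is $a=a(d)>0$ such that $t_{\mathrm{rel}}\geq\exp(L^a)$ for all large $L$.
\end{theorem}

\begin{theorem}[A frozen frame]\label{thm:frame}
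Let $d\geq4$ and $\varepsilon\in(0,1/2]$. Consider the heat-bath dynamics in $\Lambda_L$ with plus boundary conditions and with the spins in $F_{L^\varepsilon}$ frozen to $-1$. There is $a=a(d,\varepsilon)>0$ such that $t_{\mathrm{mix}}\geq\exp(L^a)$ for all $L\geq L_0(d,\beta,\varepsilon)$.
\end{theorem}

\subsection{Pinned droplets}
All of the above results follow from two propositions, which hold in both boxes.

\begin{definition}[Droplet event]
Let $\Lambda^{\mathrm{in}}:=\{x\in\Lambda:u_i(x)\geq L/4\text{ for all }i\}$. For $\ell\in\N$, let $\mD_\ell$ be the decreasing event that every connected set of plus spins in $\Lambda^{\mathrm{in}}$ has diameter at most $2\ell$.
\end{definition}

\begin{proposition}[Droplets are rare]\label{prop:rare}
If $L$ is large and $2d\log L\leq\ell\leq L/100$, then $\mu(\mD_\ell)\leq2\exp(-cL^{d-1}/\ell)$.
\end{proposition}

\begin{proposition}[Pinning]\label{prop:pinning}
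There is an integer $\kappa\geq2$ with the following property. If $\ell$ is large and $L\geq4\ell^\kappa$, then there is a nonempty set $\mA\subset\mD_\ell$ such that
\[
\mu\big(\sigma^x\notin\mA\,\big|\,\sigma\in\mA\big)\leq e^{-\ell}\qquad\text{for all }x\in\Lambda\setminus F_{\ell^\kappa}.
\]
\end{proposition}

Proposition \ref{prop:rare} is a routine Peierls estimate, proved in Section \ref{ss:rare}. The proof of Proposition \ref{prop:pinning} occupies the next two sections.

\section{The Ising Model in a Wedge}\label{sec:wedge}

\subsection{Preliminary tools}
The first lemma says that any set can be cut along a sphere on which it is sparse.

\begin{lemma}[Thin shell]\label{lem:shell}
If $n$ is large and $x\in K\subset\Z^d$, then there is an integer $r\in(n,2n]$ such that
\[
|K\cap\partial B_r(x)|\leq n^{-3/4}\,|K\cap B_{r-1}(x)|.
\]
\end{lemma}

\begin{proof}
Otherwise $|K\cap B_{2n}(x)|\geq(1+n^{-3/4})^n$, which exceeds $v_n$ for large $n$.
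\end{proof}

Next we show that a small increase of the field outweighs any change of distant boundary conditions.

\begin{lemma}[Screening]\label{lem:screening}
Let $n$ be large, $h\geq0$ and $h'\geq h+n^{-1/2}$. Suppose that $x\in V\subset B_{2n}(x)$ and that $\eta=\eta'$ on $B_{2n}(x)\setminus V$. Then
\[
\mu^{\eta'}_{V,h'}(\sigma_x)\leq\mu^{\eta}_{V,h}(\sigma_x)+\frac1n .
\]
\end{lemma}

\begin{proof}
All balls are centered at $x$, and $\delta:=h'-h$. Take independent samples $\sigma'\sim\mu^{\eta'}_{V,h'}$ and $\sigma\sim\mu^\eta_{V,h}$, and introduce the usual duplicate variables $s=(\sigma'+\sigma)/2$ and $t=(\sigma'-\sigma)/2$. Then
\[
\sigma'_y\sigma'_w+\sigma_y\sigma_w=2s_ys_w+2t_yt_w,\qquad h'\sigma'_y+h\sigma_y=(h'+h)s_y+\delta t_y .
\]
Condition on $s$, and let $A:=\{y\in V:s_y=0\}$. The field $t$ vanishes on $B_{2n}\setminus A$. On $A$ it is an Ising model with inverse temperature $2\beta$ and a field $\delta$ favoring minus, with fixed boundary values outside $B_{2n}$. It suffices to show that in this model $\bbE[t_x]\leq1/(2n)$ when $x\in A$. By monotonicity, we may take $t\equiv+1$ outside $B_{2n}$.

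We use the Edwards--Sokal coupling \cite{ES}. Let $\omega$ range over sets of ``open'' edges joining $A$ to $A\cup B_{2n}^c$. A pair $(t,\omega)$ in which every open edge joins equal spins receives weight
\[
(e^{4\beta}-1)^{|\omega|}\exp\Big(-\delta\sum_{y\in A}t_y\Big).
\]
Let $K$ be the set of sites of $A$ joined to $B_{2n}^c$ by open edges. Given $\omega$, a spin outside $K$ has nonpositive mean, so $\bbE[t_x]\leq\bbP(x\in K)$.

For $r\in(n,2n]$, put $K_r:=K\cap B_{r-1}$, and let $Y_r$ be the set of open edges from $K_r$ to $\partial B_r$. Close these edges and set $t=-1$ on $K_r$. This produces an admissible pair and multiplies the weight by at least $e^{2\delta|K_r|-4\beta|Y_r|}$. For a given value of $Y_r$ the operation is injective, because $K_r$ is the union of the new open clusters of the inner endpoints of $Y_r$. Hence
\begin{equation}\label{eq:ES}
\bbP\big(|K_r|=k,\ Y_r=Y\big)\leq e^{4\beta|Y|-2\delta k}.
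\end{equation}
Each site of $\partial B_r$ has at most one neighbor in $B_{r-1}$, so $|Y_r|\leq|K\cap\partial B_r|$. If $x\in K$, then $|K_r|\geq n$ for all $r\in(n,2n]$, and by Lemma \ref{lem:shell} we have $|Y_r|\leq n^{-3/4}|K_r|$ for one of them. Summing \eqref{eq:ES} over $r$, $k$ and $Y$ gives, for large $n$,
\[
\bbP(x\in K)\leq n\sum_{k\geq n}\exp\Big(kn^{-3/4}\big(4\beta+\log(v_n+1)\big)-2kn^{-1/2}\Big)\leq n\sum_{k\geq n}e^{-k/\sqrt n}\leq\frac1{2n}.\qedhere
\]
\end{proof}

\subsection{The profile of the wedge}
Let $\W:=\N^m\times\Z^2$, and fix all spins outside $\W$ to be $+1$. For $z\in\N^m$, we call $\{z\}\times\Z^2$ a \emph{sheet}. An edge contained in a sheet is called \emph{flat}. For $h>0$, let $\pi_h^+$ and $\pi_h^-$ be the maximal and minimal Gibbs measures on $\W$ with field $h$. Both are invariant under translations of $\Z^2$ and under permutations of the first $m$ coordinates. Let $\phi_h^\pm(z)$ be their magnetizations on the sheet $z$.

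If $z\wedge(2n+1)=z'\wedge(2n+1)$, then $\W$ looks the same within distance $2n$ of the sites $(z,0)$ and $(z',0)$. The DLR equations and Lemma \ref{lem:screening} then give, for large $n$,
\begin{equation}\label{eq:compare}
\phi^+_{h'}(z')\leq\phi^-_h(z)+\frac1n\qquad\text{whenever } h'\geq h+n^{-1/2}.
\end{equation}
Taking $z=z'$ and $n\to\infty$ shows that the intervals $(\phi_h^-(z),\phi_h^+(z))$, $h>0$, are disjoint. So for all but countably many $h$ we have $\phi_h^+\equiv\phi_h^-$, and the Gibbs measure on $\W$ is unique. We call such $h$ \emph{regular}, and then write $\pi_h$ and $\phi_h$ without superscripts.

\begin{lemma}[Broken flat edges]\label{lem:GD}
Let $q:=2e^{-\beta}$. For every regular $h$ and every finite set $\Gamma$ of flat edges,
\[
\pi_h(\text{all edges of }\Gamma\text{ are broken})\leq q^{|\Gamma|}.
\]
\end{lemma}

The proof is in Appendix \ref{app:GD}. What matters is that the bound holds for all $h$ and in all sheets, including those on the boundary between the phases. From now on $\beta_0$ is large enough that
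\begin{equation}\label{eq:beta}
8de\,q^{1/6}\leq e^{-10}.
\end{equation}
Within a sheet, at most $k3^k$ dual circuits of length $k$ surround a given site. Call a dual circuit broken if all the edges it crosses are broken. By Lemma \ref{lem:GD}, for $x\in\W$ and $k_0\geq4$,
\begin{equation}\label{eq:circuit}
\pi_h\big(\text{a broken circuit of length}\geq k_0\text{ surrounds }x\text{ in its sheet}\big)\leq\sum_{k\geq k_0}k(3q)^k\leq e^{-k_0}.
\end{equation}

\begin{lemma}[Profile]\label{lem:profile}
For every regular $h$, there is a symmetric function $g_h:\N^m\to\{-1,+1\}$ with the following properties.
\begin{enumerate}
\item Almost surely under $\pi_h$, every connected subset of the sheet $z$ on which the spin equals $-g_h(z)$ is finite.
\item $g_h(z)$ is nonincreasing in $h$ and in each coordinate of $z$.
\item If $n$ is large, $h'\geq h+n^{-1/2}$ is regular, and $z\wedge(2n+1)=z'\wedge(2n+1)$, then $g_{h'}(z')\leq g_h(z)$.
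\item $g_h(z)=-1$ whenever $\min_iz_i$ is sufficiently large, depending on $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a sheet $z$, and consider clusters of equal spins within it. By Lemma \ref{lem:GD}, there is almost surely no infinite dual path that crosses only broken edges. Two sites with opposite spins are then separated by a broken circuit, so at most one sign has an infinite cluster. By \eqref{eq:circuit}, a given site lies in a finite cluster with probability at most $e^{-4}$. Since $\pi_h$ is the unique Gibbs measure, it is tail trivial. Hence one deterministic sign $g_h(z)$ percolates almost surely. This proves (1), and also gives
\[
|\phi_h(z)-g_h(z)|\leq 1/4 .
\]
In particular $g_h$ is the sign of $\phi_h$, and so it is symmetric.

The magnetization is nonincreasing in $h$. Also $\phi_h(z)\geq\phi_h(z+e_i)$, because the shifted wedge $\W+e_i$ is obtained from $\W$ by fixing more spins to $+1$. This proves (2). Property (3) follows from \eqref{eq:compare} with $n\geq4$. For (4), take a large $n\geq h^{-2}$ and $x=(z,0)$ with $\min_iz_i>2n$. Lemma \ref{lem:screening} gives $\phi_h(z)\leq\mu^-_{B_{2n}(x),0}(\sigma_x)+1/n\leq1/4$, so $g_h(z)=-1$.
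\end{proof}

\subsection{Stabilization of the profile}
To place the profile on a cube, we need a quantitative bound on the distance beyond which it no longer changes.

\begin{proposition}[Stabilization]\label{prop:stabilization}
For every small $\varepsilon>0$, there are a regular $h\in(0,\varepsilon)$ and an integer $R\leq\varepsilon^{-C}$ such that
\[
g_h(z)=g_h(z\wedge R)\quad\text{for all }z\in\N^m,\qquad\text{and}\qquad g_h(R,\dots,R)=-1 .
\]
\end{proposition}

\begin{proof}
Extend $g_h$ to $(\N\cup\{\infty\})^m$ by setting $g_h(z):=\lim_{M\to\infty}g_h(z\wedge M)$. Properties (2) and (3) of Lemma \ref{lem:profile} remain valid. Let $\mZ_j$ be the set of points with at most $j$ finite coordinates. Call an open interval \emph{$j$-stable} if the restriction of $g_h$ to $\mZ_j$ is the same for all regular $h$ in that interval. By Lemma \ref{lem:profile}(4), the interval $(0,\varepsilon)$ is $0$-stable.

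Suppose that $I\subset(0,\varepsilon)$ is $(j-1)$-stable and has length $3\delta$. Put $N:=2\lceil\delta^{-2}\rceil+1$. Fix a regular $h_0$ in the left third of $I$, and let $h$ be any regular point in the right third. Suppose that $z\in\mZ_j$ has a finite coordinate that is at least $N$, and let $\hat z\in\mZ_{j-1}$ be obtained by replacing this coordinate with $\infty$. Properties (2) and (3), together with $(j-1)$-stability, yield
\[
g_h(\hat z)\leq g_h(z)\leq g_{h_0}(\hat z)=g_h(\hat z).
\]
Thus $g_h(z)=g_{h_0}(\hat z)$ does not depend on $h$. At most $N^m$ other points of $\mZ_j$ remain, and at each of them $h\mapsto g_h(z)$ changes sign at most once. Hence the right third of $I$ contains a $j$-stable interval of length $\delta/(N^m+1)$. For small $\varepsilon$, this length is at least $(3\delta)^{2m+2}$.

By induction, $(0,\varepsilon)$ contains an $m$-stable interval of length $3\delta=\varepsilon^{(2m+2)^m}$. Choose $h_0$ and $h$ in it as above, and set $R:=2\lceil\delta^{-2}\rceil+1$. Then, for all $z$,
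\[
g_h(z)\leq g_h(z\wedge R)\leq g_{h_0}(z)=g_h(z).
\]
The choice $z=(\infty,\dots,\infty)$ gives the last assertion.
\end{proof}

\section{Proof of the Pinning Estimate}\label{sec:pinning}

Throughout this section $\ell$ is large and $n:=\ell^{2d}$. We apply Proposition \ref{prop:stabilization} with $\varepsilon=\ell^{-d-1}$ to obtain $h$ and $R$, and we choose the integer $\kappa=\kappa(d)$ so that
\begin{equation}\label{eq:parameters}
h\leq\ell^{-d-1},\qquad R+4n\leq\ell^\kappa .
\end{equation}
We write $\pi:=\pi_h$ and $g:=g_h$. We also regard $g$ as a configuration on $\W$ that is constant on each sheet.

\subsection{Preliminaries}
For a configuration $\tau$ on $\W$, let $D(\tau):=\{y\in\W:\tau_y\neq g_y\}$ be its set of \emph{defects}. A \emph{patch} of $\tau$ is a connected component of the intersection of $D(\tau)$ with a sheet. Every flat edge leaving a patch is broken. The next definition lets us detect a large cluster of defects of two configurations by looking at only one of them.

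\begin{definition}[Heavy sites]
A site $y\in\W$ is \emph{heavy} for $\tau$ if there is a connected set $A$ with $y\in A\subset\W\cap B_{4\ell}(y)$ and $|A|\geq\ell/2$ such that at least $|A|/6$ flat edges with both endpoints in $A$ are broken in $\tau$.
\end{definition}

\begin{lemma}\label{lem:heavy}
If $y_1,\dots,y_j\in\W$ are at mutual distances greater than $8\ell$, then
\[
\pi(y_1,\dots,y_j\text{ are all heavy})\leq e^{-4\ell j}.
\]
\end{lemma}

\begin{proof}
At most $(2de)^k$ connected sets of size $k$ contain a given site, and each contains at most $2k$ flat edges. The sets belonging to different $y_i$ are disjoint. By Lemma \ref{lem:GD} and \eqref{eq:beta}, the probability is at most
\[
\Big(\sum_{k\geq\ell/2}(2de)^k\,4^k\,q^{k/6}\Big)^j\leq(2e^{-5\ell})^j\leq e^{-4\ell j}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:chain}
Let $\sigma,\tau$ be configurations on $\W$, and let $y$ belong to a connected subset of $D(\sigma)\cup D(\tau)$ of diameter at least $\ell$. Suppose that all patches of $\sigma$ and of $\tau$ that meet $B_\ell(y)$ have diameter at most $2\ell$. Then $y$ is heavy for $\sigma$ or for $\tau$. Moreover, the broken edges witnessing this can be chosen so that each has an endpoint connected to $y$ within $(D(\sigma)\cup D(\tau))\cap B_{4\ell}(y)$.
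\end{lemma}

\begin{proof}
Choose a path in $(D(\sigma)\cup D(\tau))\cap B_\ell(y)$ from $y$ to a site at distance at least $\ell/2$ from $y$. Set $a_1:=y$. Given $a_i$, let $Q_i$ be a patch of $\sigma$ or of $\tau$ containing $a_i$, let $b_i$ be the last site of the path in $Q_i$, and let $a_{i+1}$ be the next site of the path, if there is one. This produces a finite sequence of distinct patches.

Let $\Gamma_i$ be the set of flat edges joining $Q_i$ to the infinite component of its complement in its sheet. These edges are broken in the configuration to which $Q_i$ belongs. They are dual to a circuit, so their endpoints form a connected set of at most $2|\Gamma_i|$ sites. Every column of the sheet that meets $Q_i$ contains at least two edges of $\Gamma_i$, so $Q_i$ meets at most $|\Gamma_i|/2$ columns.

Join each of $a_i$ and $b_i$ by a horizontal segment to the rightmost site of $Q_i$ in its row. That site is an endpoint of an edge of $\Gamma_i$. Let $A_i$ consist of these two segments and all endpoints of edges of $\Gamma_i$. Then $A_i$ is connected, it contains $a_i$ and $b_i$, it lies in $B_{3\ell+1}(y)$, and $|A_i|\leq3|\Gamma_i|$.

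The set $A:=\bigcup_iA_i$ is connected and contains both ends of the path, so $|A|\geq\ell/2$. Also $\sum_i|\Gamma_i|\geq|A|/3$. Distinct patches of the same configuration have disjoint sets $\Gamma_i$, because a broken flat edge has exactly one defect as an endpoint. One of the two configurations therefore contributes at least $|A|/6$ distinct broken edges. Each of them has an endpoint in $\bigcup_iQ_i$, which is a connected subset of $(D(\sigma)\cup D(\tau))\cap B_{3\ell}(y)$ containing $y$.
\end{proof}

\subsection{The restricted ensemble}
Let $L\geq4\ell^\kappa$. Define a reference configuration $G$ by $G:=+1$ outside $\Lambda$, and
\[
G_x:=g\big(\text{the $m$ smallest of }u_1(x),\dots,u_d(x)\big),\qquad x\in\Lambda.
\]
This is well defined because $g$ is symmetric. For a configuration $\sigma$ on $\Lambda$, we write $D(\sigma):=\{x\in\Lambda:\sigma_x\neq G_x\}$. Set
\begin{equation}\label{eq:A}
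\mA:=\{\sigma:\text{every connected component of }D(\sigma)\text{ has diameter at most }2\ell\},\qquad\nu:=\mu(\cdot\,|\,\mA).
\end{equation}
Then $G\in\mA$. Since $L/4\geq R$, Proposition \ref{prop:stabilization} gives $G=-1$ on $\Lambda^{\mathrm{in}}$, and hence $\mA\subset\mD_\ell$.

Call $x\in\Lambda$ a \emph{wedge site} if $u_i(x)\geq\ell^\kappa$ for at least two indices $i$.

\begin{lemma}[Local form of $G$]\label{lem:local}
Let $x$ be a wedge site. After applying a symmetry of $\Lambda$, and lifting any periodic coordinates to $\Z$, we have $\Lambda\cap B_{4n}(x)=\W\cap B_{4n}(x)$, and $G=g$ on this set.
\end{lemma}

\begin{proof}
In the cube, reflect and permute the coordinates so that $x_i\leq(L+1)/2$ for all $i$ and $x_{d-1},x_d\geq\ell^\kappa$. These operations preserve $G$. By \eqref{eq:parameters}, every $y\in B_{4n}(x)$ satisfies $L+1-y_i\geq R$ for all $i$, and $y_{d-1},y_d\geq R$. So $y\in\Lambda$ if and only if $y\in\W$. In that case $u_i(y)\wedge R=y_i\wedge R$ for all $i$, and the last two of these numbers equal $R$. Proposition \ref{prop:stabilization} gives $G_y=g(y_1,\dots,y_m)$. The same argument applies in $\Lambda_L^{\per}$, where the ball does not wrap around because $L\geq16n$.
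\end{proof}

\subsection{Exchanging a cluster}
The measure $\nu$ has no magnetic field. We now show that it nevertheless inherits the stability of $\pi$. Moving a set of $k$ sites from a sample of $\nu$ to a sample of $\pi$ costs a factor of at most $e^{2hk}$ on account of the field, while it creates on the order of $k/\ell^d$ well-separated heavy sites. By \eqref{eq:parameters}, the second effect dominates.

\begin{proposition}[Large defects are rare]\label{prop:exchange}
Let $x$ be a wedge site, and let $E_x$ be the event that $x$ belongs to a component of $D(\sigma)$ of diameter at least $\ell$. Then $\nu(E_x)\leq e^{-2\ell}$.
\end{proposition}

\begin{proof}
We use the identification of Lemma \ref{lem:local}, and write $B_r$ for $B_r(x)$. The two notions of defect agree in $B_{4n}$. We regard $\pi$ as a measure on the finitely many configurations on $\W\cap B_{4n}$.

\medskip
\emph{Step 1: A good auxiliary sample.}
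Let $\mG$ be the event that no site of $\W\cap B_{3n}$ is heavy for $\tau$, and that all patches of $\tau$ meeting $B_{3n}$ have diameter at most $2\ell$. This event depends only on the spins in $B_{4n}$. By Lemma \ref{lem:profile}(1), a patch of diameter greater than $2\ell$ is almost surely surrounded by a broken circuit of length at least $4\ell$. So \eqref{eq:circuit} and Lemma \ref{lem:heavy} give
\[
\pi(\mG)\geq1-2|B_{3n}|e^{-4\ell}\geq1/2 .
\]
Applying Lemma \ref{lem:chain} with both configurations equal to $\tau$, we see that on $\mG$ every component of $D(\tau)$ meeting $B_{2n}$ has diameter less than $\ell$.

\medskip
\emph{Step 2: The exchange.}
Fix $\sigma\in\mA\cap E_x$ and $\tau\in\mG$. Let $U:=(D(\sigma)\cup D(\tau))\cap B_{3n}$, and let $K$ be the connected component of $x$ in $U$. It has diameter at least $\ell$. Let $r$ be the smallest radius provided by Lemma \ref{lem:shell}, and put
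\[
K^\circ:=K\cap B_{r-1},\qquad Y:=K\cap\partial B_r,\qquad k:=|K^\circ| .
\]
Then $k\geq1$ and $|Y|\leq n^{-3/4}k$. We will repeatedly use the following observation:
\begin{equation}\label{eq:neighbors}
\text{if $w\notin K^\circ\cup Y$ is adjacent to $K^\circ$, then $w\notin U$, and so $\sigma_w=\tau_w=G_w$.}
\end{equation}
This includes sites $w\notin\Lambda$, at which all three spins are $+1$. Define
\[
\tilde\sigma:=\begin{cases}\tau&\text{on }K^\circ,\\ G&\text{on }Y,\\ \sigma&\text{elsewhere,}\end{cases}
\qquad\qquad
\tilde\tau:=\begin{cases}\sigma&\text{on }K^\circ,\\ \tau&\text{elsewhere.}\end{cases}
\]
This map has three properties.

First, $\tilde\sigma\in\mA$. Indeed, by \eqref{eq:neighbors}, each component of $D(\tilde\sigma)$ is either contained in $K^\circ$ or disjoint from it. In the first case it lies in a component of $D(\tau)$ meeting $B_{2n}$, and in the second case it lies in a component of $D(\sigma)$.

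Second, the map is injective once $r$, $Y$ and $\sigma|_Y$ are fixed. Indeed,
\[
U=Y\cup\big((D(\tilde\sigma)\cup D(\tilde\tau))\cap B_{3n}\big),
\]
so one can recover $K^\circ$ and undo the exchange.

Third,
\begin{equation}\label{eq:weights}
\nu(\sigma)\,\pi(\tau)\leq e^{2hk+8d\beta|Y|}\,\nu(\tilde\sigma)\,\pi(\tilde\tau).
\end{equation}
To see this, note that $\nu(\sigma)/\nu(\tilde\sigma)$ and $\pi(\tau)/\pi(\tilde\tau)$ are ratios of Boltzmann weights, the latter by the DLR equations. By \eqref{eq:neighbors}, the sum $\sigma_y\sigma_w+\tau_y\tau_w$ is unchanged on every edge $\{y,w\}$ that does not meet $Y$. It changes by at most $4$ on each of the at most $2d|Y|$ remaining edges. The field acts only on $\tau$, which changes at no more than $k$ sites.

\medskip
\emph{Step 3: The configuration $\tilde\tau$ has many heavy sites.}
Let $y\in K^\circ$ satisfy $B_{4\ell}(y)\cap Y=\emptyset$. Lemma \ref{lem:chain} applies to $\sigma$ and $\tau$ at $y$. Since $\tau\in\mG$, the site $y$ is heavy for $\sigma$. A path from $y$ in $U\cap B_{4\ell}(y)$ stays in $K$ and avoids $Y$, so it stays in $K^\circ$. Thus each witnessing edge has one endpoint in $K^\circ$. Its other endpoint is in $B_{4\ell}(y)$, and so not in $Y$. By \eqref{eq:neighbors}, $\tilde\tau=\sigma$ at both endpoints. Hence $y$ is heavy for $\tilde\tau$.

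Since $n^{-3/4}=\ell^{-3d/2}$, the number of such sites $y$ is at least $k-(9\ell)^d|Y|\geq k/2$. Put
\[
b:=2(17\ell)^d,\qquad j(k):=\lceil k/b\rceil .
\]
A greedy choice yields $j(k)$ sites of $B_{2n}$ that are heavy for $\tilde\tau$ and at mutual distances greater than $8\ell$. By Lemma \ref{lem:heavy}, the $\pi$-probability that such sites exist is at most
\begin{equation}\label{eq:many}
(v_ne^{-4\ell})^{j(k)}\leq e^{-3\ell j(k)}.
\end{equation}

\medskip
\emph{Step 4: Summation.}
For given $r$ and $k$, there are at most $(2v_n+1)^{n^{-3/4}k}$ choices of the pair $(Y,\sigma|_Y)$. Using injectivity, \eqref{eq:weights} and \eqref{eq:many}, we obtain
\[
\nu(E_x)\,\pi(\mG)\leq n\sum_{k=1}^{v_n}\exp\Big(2hk+n^{-3/4}k\big(8d\beta+\log(2v_n+1)\big)-3\ell j(k)\Big).
\]
Now $k\leq b\,j(k)$, while $hb=O(\ell^{-1})$ and $n^{-3/4}b=O(\ell^{-d/2})$. For large $\ell$, the exponent is therefore at most $(1-3\ell)j(k)\leq1-3\ell$. Since $n$ and $v_n$ are polynomial in $\ell$, we conclude that $\nu(E_x)\leq2nv_ne^{1-3\ell}\leq e^{-2\ell}$.
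\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pinning}]
Take $\mA$ as in \eqref{eq:A}, and let $x\in\Lambda\setminus F_{\ell^\kappa}$. Every neighbor of $x$ in $\Lambda$ is a wedge site. Suppose that $\sigma\in\mA$ and $\sigma^x\notin\mA$. Then flipping $x$ adds it to the set of defects, and its component in $D(\sigma^x)$ has diameter greater than $2\ell$. This forces $E_y$ to occur for some neighbor $y\in\Lambda$ of $x$, since otherwise that component would lie in $B_\ell(x)$. By Proposition \ref{prop:exchange}, $\nu(\sigma^x\notin\mA)\leq2de^{-2\ell}\leq e^{-\ell}$.
\end{proof}

\section{Proofs of the Main Results}\label{sec:proofs}

\subsection{The cost of a droplet}\label{ss:rare}

\begin{proof}[Proof of Proposition \ref{prop:rare}]
A \emph{contour} is a connected component of the union of the closed unit $(d-1)$-cells dual to broken edges. We write $|\gamma|$ for the number of cells in a contour $\gamma$. Each contour is the boundary of a subset of $\Lambda$, its interior. This is also true in $\Lambda_L^{\per}$. Indeed, any closed path can be deformed away from $\Lambda$, and so crosses the contour an even number of times, and the complement of $\Lambda$ is connected because $m\geq2$.

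A spin is minus exactly when it lies in the interiors of an odd number of contours. Flipping interiors shows that any distinct $\gamma_1,\dots,\gamma_j$ all occur with probability at most $\prod_ie^{-2\beta|\gamma_i|}$. There are at most $L^dC^k$ possible contours with $k$ cells. Let $X$ be the total number of cells in contours with at least $\ell$ cells. For $\beta_0$ large enough and $\ell\geq2d\log L$,
\begin{equation}\label{eq:X}
\mu(e^X)\leq\prod_{\gamma:\,|\gamma|\geq\ell}\big(1+e^{(1-2\beta)|\gamma|}\big)\leq\exp\Big(L^d\sum_{k\geq\ell}e^{-k}\Big)\leq2 .
\end{equation}

The set $\Lambda^{\mathrm{in}}\cap\{x_1=\lceil L/2\rceil\}$ contains at least $cL^{d-1}/\ell^2$ disjoint two-dimensional squares with $2\ell+2$ sites per side. On $\mD_\ell$, none of them has a plus crossing between opposite sides. By planar duality, each contains a self-avoiding path of at least $2\ell+2$ minus sites in which diagonal steps are allowed.

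Consecutive sites of such a path lie in the interiors of the same contours. For a diagonal step, this is because the two edges of a lattice path joining them are either both unbroken, or both broken with intersecting dual cells. So some contour has the whole path in its interior. This contour crosses the line in direction $e_1$ through each site of the path, and in particular it has at least $\ell$ cells. Different sites of the hyperplane give different lines. Hence $X\geq cL^{d-1}/\ell$ on $\mD_\ell$, and the result follows from \eqref{eq:X} and Markov's inequality.
\end{proof}

\subsection{Logarithmic Sobolev constants}

\begin{proof}[Proof of Theorem \ref{thm:bottleneck}]
Take $\ell:=\lceil2d\log L\rceil$, and let $\mA$ be given by Proposition \ref{prop:pinning}. The bound on $\mu(\mA)$ follows from Proposition \ref{prop:rare}. Moreover,
\[
\lambda\leq|F_{\ell^\kappa}|+L^de^{-\ell}\leq dL(2\ell^\kappa)^{d-1}+1\leq L(\log L)^C.\qedhere
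\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LSI}]
The inequality $\cLS\geq4\cMLS$ follows from $(s-t)(\log s-\log t)\geq4(\sqrt s-\sqrt t)^2$. Let $\mA$ and $\lambda$ be as in Theorem \ref{thm:bottleneck}, let $\rho(\sigma)$ be the Hamming distance from $\sigma$ to $\mA$, and set
\[
f(\sigma):=L^{-3d\rho(\sigma)} .
\]
One spin flip changes $\mu(\sigma)$ by a factor of at most $e^{4d\beta}$. Hence $\mu(\rho=k)\leq(L^de^{4d\beta})^k\mu(\mA)$, and for large $L$,
\[
\mu\big(f\,1_{\{\rho=k\}}\big)\leq L^{-dk}\mu(\mA),\qquad k\geq0 .
\]
It follows that $\mu(\mA)\leq\mu(f)\leq2\mu(\mA)<1$ and $\mu(f\log f)\geq-\mu(\mA)$. Therefore
\[
\Ent_\mu(f)\geq\mu(\mA)\Big(\log\frac1{2\mu(\mA)}-1\Big)\geq c\,\mu(\mA)\,\frac{L^{d-1}}{\log L}.
\]
On the other hand, a spin flip changes $\rho$ by at most one. By detailed balance and the bound $c(x,\sigma)\leq1$,
\[
\mE(f,\log f)\leq3d\log L\sum_{x\in\Lambda}\mu\big(f\,1_{\{\rho(\sigma^x)=\rho(\sigma)+1\}}\big)\leq3d\log L\,(\lambda+2)\,\mu(\mA).
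\]
Here the configurations with $\rho=0$ contribute $\lambda\mu(\mA)$ to the sum, and the others contribute at most $L^d\sum_{k\geq1}L^{-dk}\mu(\mA)\leq2\mu(\mA)$. Dividing the last two displays completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:uniform}]
Let $\mathcal L_\mA$ be the generator of the process killed on leaving $\mA$, which is self-adjoint in $L^2(\mA,\mu)$. The function $\psi:=1_\mA/\sqrt{\mu(\mA)}$ has norm one and satisfies $\mE(\psi,\psi)\leq\lambda$. By the spectral theorem and Jensen's inequality, the probability of staying in $\mA$ up to time $t$ is
\[
\langle\psi,e^{t\mathcal L_\mA}\psi\rangle_\mu\geq e^{-t\mE(\psi,\psi)}\geq e^{-\lambda t}.
\]
At $t=t_{\mathrm{unif}}$ this probability is at most $2\mu(\mA)$. So $\lambda\,t_{\mathrm{unif}}\geq-\log(2\mu(\mA))$, and the result follows from Theorem \ref{thm:bottleneck}.
\end{proof}

\subsection{Stretched exponential lower bounds}

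\begin{proof}[Proof of Theorem \ref{thm:periodic}]
Take $\ell:=\lfloor(L/4)^{1/\kappa}\rfloor$, and let $\mA$ be given by Proposition \ref{prop:pinning}. The frame is empty, so $\mE(1_\mA,1_\mA)\leq L^de^{-\ell}\mu(\mA)$. By Proposition \ref{prop:rare}, $\Var_\mu(1_\mA)\geq\mu(\mA)/2$. Hence $t_{\mathrm{rel}}\geq e^\ell/(2L^d)$, and we may take $a=1/(2\kappa)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:frame}]
Put $F:=F_{L^\varepsilon}$ and $\ell:=\lfloor L^{\varepsilon/\kappa}\rfloor$, and let $\mA$ be given by Proposition \ref{prop:pinning}. Let $(\sigma_t)$ be the heat-bath dynamics in $\Lambda_L$ in which no spins are frozen, but every update leading out of $\mA$ is rejected. Start it from its stationary law $\mu(\cdot\,|\,\mA)$. Let $(\sigma'_t)$ be the dynamics with $F$ frozen, started from the all-minus configuration. Drive both processes with the same clocks and uniform variables.

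By monotonicity of heat-bath updates, $\sigma'_t\leq\sigma_t$ until the first rejection at a site outside $F$. Up to time $T:=e^{\ell/2}$, the expected number of such rejections is at most $TL^de^{-\ell}=o(1)$. Since $\mA\subset\mD_\ell$ and $\mD_\ell$ is decreasing, we get $\bbP(\sigma'_T\in\mD_\ell)=1-o(1)$.

The stationary law of $(\sigma'_t)$ is $\mu(\cdot\,|\,\sigma\equiv-1\text{ on }F)$. By Proposition \ref{prop:rare}, it gives $\mD_\ell$ probability at most
\[
2\,(1+e^{4d\beta})^{|F|}\exp(-cL^{d-1}/\ell).
\]
This tends to zero, because $|F|\leq CL^{(d+1)/2}$, $\ell\leq L^{1/4}$ and $d\geq4$. Thus $t_{\mathrm{mix}}\geq T$ for large $L$, and we may take $a=\varepsilon/(2\kappa)$.
\end{proof}

\appendix
\section{Gaussian Domination in One Direction}\label{app:GD}

The following is the transfer matrix argument of \cite{FSS}. We include it to make clear that it needs translation invariance in only one direction at a time.

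\begin{proof}[Proof of Lemma \ref{lem:GD}]
Consider the Ising measure $\bbP_N$ with field $h$ on $\{1,\dots,N\}^m\times(\Z/N\Z)^2$, with plus boundary conditions. Every local limit point of $\bbP_N$ as $N\to\infty$ is a Gibbs measure on $\W$, and so equals $\pi_h$ when $h$ is regular. It is therefore enough to prove the bound for $\bbP_N$.

Fix one of the two periodic directions, and write a configuration as a sequence $(s_i)_{i\in\Z/N\Z}$ of slices $s_i\in\{-1,+1\}^\Sigma$ perpendicular to it. Let $H(s)$ collect the terms of the Boltzmann exponent that involve a single slice, including the field and the boundary condition. For $w=(w_i)_i$ with $w_i\in\R^\Sigma$, define
\[
Z(w):=\sum_{(s_i)}\ \prod_i\exp\Big(H(s_i)-\frac\beta2\|s_{i+1}-s_i-w_i\|_2^2\Big).
\]
The terms of $Z(0)$ are proportional to the probabilities under $\bbP_N$.

Let $\xi$ be a centered Gaussian vector in $\R^\Sigma$ with covariance $\beta I$. Define a linear map $J$ from functions of a slice to $L^2(\xi)$ by $J1_{\{s\}}:=e^{H(s)/2}e^{\mathrm{i}\,\xi\cdot s}$. Let $M_i$ be the unitary operator of multiplication by $e^{-\mathrm{i}\,\xi\cdot w_i}$. The matrix $J^*M_iJ$ has entries
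\[
\exp\Big(\frac{H(s)+H(s')}2-\frac\beta2\|s'-s-w_i\|_2^2\Big).
\]
By cyclicity of the trace and H\"older's inequality for Schatten norms,
\[
Z(w)=\Tr\prod_{i}\big(M_iJJ^*\big)\leq\Tr\,(JJ^*)^N=Z(0).
\]

Now let $\Gamma'$ be a set of edges in the chosen direction, and prescribe an increment $\pm2$ of the spin across each of them. Let $w$ equal these increments on $\Gamma'$ and vanish elsewhere. A configuration with the prescribed increments has $e^{2\beta|\Gamma'|}$ times as much weight in $Z(w)$ as in $Z(0)$. The prescribed increments therefore have probability at most $e^{-2\beta|\Gamma'|}$. Summing over their signs, all edges of $\Gamma'$ are broken with probability at most $(2e^{-2\beta})^{|\Gamma'|}$.

Finally, at least half of the edges of $\Gamma$ point in the same flat direction. The probability in the lemma is thus at most $(2e^{-2\beta})^{|\Gamma|/2}\leq q^{|\Gamma|}$.
\end{proof}

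\begin{thebibliography}{99}

\bibitem{vB} H. van Beijeren, \emph{Interface sharpness in the Ising system}, Comm. Math. Phys. \textbf{40} (1975), 1--6.

\bibitem{vdB} J. van den Berg, \emph{A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet}, Comm. Math. Phys. \textbf{152} (1993), 161--166.

\bibitem{BM} T. Bodineau and F. Martinelli, \emph{Some new results on the kinetic Ising model in a pure phase}, J. Stat. Phys. \textbf{109} (2002), 207--235.

\bibitem{CCO} D. Capocaccia, M. Cassandro and E. Olivieri, \emph{A study of metastability in the Ising model}, Comm. Math. Phys. \textbf{39} (1974), 185--205.

\bibitem{CMST} P. Caputo, F. Martinelli, F. Simenhaus and F. L. Toninelli, \emph{``Zero'' temperature stochastic 3D Ising model and dimer covering fluctuations: a first step towards interface mean curvature motion}, Comm. Pure Appl. Math. \textbf{64} (2011), 778--831.

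\bibitem{DS} P. Diaconis and L. Saloff-Coste, \emph{Logarithmic Sobolev inequalities for finite Markov chains}, Ann. Appl. Probab. \textbf{6} (1996), 695--750.

\bibitem{Dobrushin} R. L. Dobrushin, \emph{Gibbs state describing coexistence of phases for a three-dimensional Ising model}, Theory Probab. Appl. \textbf{17} (1972), 582--600.

\bibitem{ES} R. G. Edwards and A. D. Sokal, \emph{Generalization of the Fortuin--Kasteleyn--Swendsen--Wang representation and Monte Carlo algorithm}, Phys. Rev. D \textbf{38} (1988), 2009--2012.

\bibitem{FV} S. Friedli and Y. Velenik, \emph{Statistical Mechanics of Lattice Systems}, Cambridge University Press, 2017.

\bibitem{FSS} J. Fr\"ohlich, B. Simon and T. Spencer, \emph{Infrared bounds, phase transitions and continuous symmetry breaking}, Comm. Math. Phys. \textbf{50} (1976), 79--95.

\bibitem{GG} S. Ganguly and R. Gheissari, \emph{Polynomial mixing for 2D Ising with plus boundary conditions}, arXiv:2611.31180 (2026).

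\bibitem{HF} D. A. Huse and D. S. Fisher, \emph{Dynamics of droplet fluctuations in pure and random Ising systems}, Phys. Rev. B \textbf{35} (1987), 6841--6846.

\bibitem{JL} J. Jiang and S. Lang, \emph{No roughening transition for the Ising model on $\Z^d$ with $d\geq4$}, arXiv:2611.27805 (2026).

\bibitem{Lacoin} H. Lacoin, \emph{Approximate Lifshitz law for the zero-temperature stochastic Ising model in any dimension}, Comm. Math. Phys. \textbf{318} (2013), 291--305.

\bibitem{Lifshitz} I. M. Lifshitz, \emph{Kinetics of ordering during second-order phase transitions}, Sov. Phys. JETP \textbf{15} (1962), 939--942.

\bibitem{LMST} E. Lubetzky, F. Martinelli, A. Sly and F. L. Toninelli, \emph{Quasi-polynomial mixing of the 2D stochastic Ising model with ``plus'' boundary up to criticality}, J. Eur. Math. Soc. \textbf{15} (2013), 339--386.

\bibitem{Martinelli} F. Martinelli, \emph{On the two-dimensional dynamical Ising model in the phase coexistence region}, J. Stat. Phys. \textbf{76} (1994), 1179--1246.

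\bibitem{MT} F. Martinelli and F. L. Toninelli, \emph{On the mixing time of the 2D stochastic Ising model with ``plus'' boundary conditions at low temperature}, Comm. Math. Phys. \textbf{296} (2010), 175--213.

\bibitem{SS} R. H. Schonmann and S. B. Shlosman, \emph{Constrained variational problem with applications to the Ising model}, J. Stat. Phys. \textbf{83} (1996), 867--905.

\bibitem{Sheffield} S. Sheffield, \emph{Random surfaces}, Ast\'erisque \textbf{304} (2005).

\bibitem{Spohn} H. Spohn, \emph{Interface motion in models with stochastic dynamics}, J. Stat. Phys. \textbf{71} (1993), 1081--1132.

\bibitem{SZ} D. W. Stroock and B. Zegarlinski, \emph{The logarithmic Sobolev inequality for discrete spin systems on a lattice}, Comm. Math. Phys. \textbf{149} (1992), 175--193.

\end{thebibliography}

\end{document}
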